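# Bernstein–Sato polynomials of symmetric determinantal ideals, and the strong monodromy conjecture for invariant ideals of matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Bernstein–Sato polynomial, with all multiplicities, of every ideal of nonmaximal minors of a generic symmetric matrix. The same proof handles all powers of these ideals, and their analogues for rectangular and skew-symmetric matrices. We also prove the strong monodromy conjecture, including the bound on pole orders, for every invariant ideal on these three spaces of matrices.

## 1. Introduction

Let $X$ be one of the following spaces of complex matrices, with its usual action of $G$.

| $X$ | $G$ | $\theta$ | $\beta$ |
|---|---|---|---|
| symmetric $n\times n$ | $GL_n$ | $1/2$ | $0$ |
| rectangular $n\times(n+\beta)$ | $GL_n\times GL_{n+\beta}$ | $1$ | $\beta\ge0$ |
| skew-symmetric of size $2n$, resp. $2n+1$ | $GL_{2n}$, resp. $GL_{2n+1}$ | $2$ | $0$, resp. $2$ |

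In the skew case, a *$j$-minor* means the Pfaffian of a principal submatrix of size $2j$, and *rank* means half the usual rank. Put $S=\mathbb C[X]$. Let $I_j$ be the ideal of $j$-minors, with $I_0=S$. The matrices of rank at most $i$ have codimension
$$\nu_i=(n-i)\bigl(1+\beta+\theta(n-i-1)\bigr).$$
We write $b_I(s)$ for the unshifted Bernstein–Sato polynomial of an ideal $I$ [BMS]. The strong monodromy conjecture predicts that a pole of order $m$ of the motivic or topological zeta function of $I$ is a root of $b_I$ of multiplicity at least $m$.

### Previous results

- The polynomial $b_{I_n}$ is classical when $I_n$ is principal. The other cases of $b_{I_n}$ are due to Lőrincz, Raicu, Walther and Weyman [LRWW].
- For rectangular matrices, Chen and Zuo [CZ] computed every $b_{I_r}$ and deduced the strong monodromy conjecture for $I_r$. They announce the analogous formula for Pfaffians. They also report an earlier criterion of theirs for the existence of roots, and a proof by Shi and Zuo, without pole orders, of the conjecture for rectangular and Pfaffian $I_r$.
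- For symmetric matrices, Doan [Do] computed the local topological zeta function of $I_r$. The strong monodromy conjecture is obtained there, and by Lyu and Zhang [LZ], only for $r=n$.
- For arbitrary $G$-stable ideals, Henriques and Varbaro [HV] computed the multiplier ideals, and hence the largest root of $b_I$.

### New results

Fix integers $0\le r<n$, $a\ge1$ and $a'\ge0$ such that $I=I_r^aI_{r+1}^{a'}$ is a proper ideal. Put
$$l=a+a',\qquad t=rl+a',\qquad N_i=t-li\quad(0\le i\le r).$$
For $\rho\in\mathbb C$ put $u_i=N_i\rho-\nu_i$ and
$$J=J(\rho)=\{\,0\le i\le r:\ u_i\in\mathbb Z,\ 0\le u_i<N_i\,\}.$$

**Theorem A.** *The number $-\rho$ is a root of $b_I$ if and only if $J\neq\emptyset$. Its multiplicity is then*
$$m=\begin{cases}
|J|&\text{if } l\rho\in\theta+\mathbb Z\quad\text{(case 1)},\\
\lfloor |J|/2\rfloor+1&\text{if }\theta=1/2\text{ and }l\rho\in\mathbb Z\quad\text{(case 2)},\\
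1&\text{otherwise}\quad\text{(case 3)}.
\end{cases}$$

For the $r$-minors of a symmetric matrix, with $1\le r<n$, the roots are therefore
$$-\frac{\binom{n-i+1}{2}+u}{r-i},\qquad 0\le i<r,\quad 0\le u<r-i.$$
The multiplicities follow a different rule from the rectangular case. For example, take $n=7$ and $r=5$. Then $|J(6)|=3$ and $|J(11/2)|=2$, and both roots are double. The rectangular rule would give multiplicities $3$ and $1$.

**Theorem B.** *Let $I$ be any nonzero proper $G$-stable ideal of $S$. The order of $-\rho$ as a pole of the motivic or topological zeta function of $I$, global or local at the origin, is at most its multiplicity as a root of $b_I$. In particular, $b_I(s)Z_I^{\rm top}(s)$ is a polynomial.*

Here motivic series have coefficients in the completed Grothendieck ring $\widehat{\mathcal M}$. A series has order at most $m$ at $-\rho$ if it is an $\widehat{\mathcal M}[T]$-combination of products of factors $(1-\mathbb L^{-\nu}T^N)^{-1}$, where each product has at most $m$ factors with $\nu=\rho N$.

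To my knowledge, the symmetric case of Theorem A and its formula for powers and products are new. For $l=1$ the theorem recovers the formula of [CZ] and covers the Pfaffian case announced there. Theorem B extends the known cases to all powers, symbolic powers, products and sums of determinantal ideals, and to all other invariant ideals.

### Method

The key idea comes from [CZ]. The vector fields $x\mapsto xux$ give relations in the graph module. Capelli operators turn these relations into an upper bound, and a Gaussian integral shows that the bound is sharp.

The product bound used in [CZ] is not sharp for symmetric matrices. We therefore determine *all* invariant consequences of the relations (Proposition 3). For the lower bound we deform the Gaussian integral by a second parameter, and remove unwanted poles with antiholomorphic Capelli operators.

Theorem B also detects multiplicities by Mellin poles. There we integrate over a real cycle, in the tradition of Malgrange [Ma].

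## 2. Standard facts

Let $D$ be the Weyl algebra of $X$, let $\mathcal E\in D$ be the Euler operator, and let $P\mapsto P^*$ denote formal transposition.

**The polynomial $b_I$.** Let $f=(f_k)$ generate $I$. Define $\pi:\mathbb C[z]\to S$ by $z_k\mapsto f_k$, and put $\vartheta=\sum z_k\partial_{z_k}$. Identify the element $h\partial_z^\alpha\delta$ of the graph module with the operator $h\pi(-\partial_z)^\alpha$. The definition in [BMS] then says that $b_I$ generates the ideal of polynomials $b$ satisfying an identity
$$\pi\, b(\vartheta)=\sum_jP_j\,\pi\, Q_j.\tag{1}$$
Here $P_j\in D$, and each $Q_j$ is a polynomial differential operator in $z$ that raises degrees by one. The polynomial $b_I$ is independent of the generators and is unchanged by a smooth factor. It is a multiple of the polynomial of the restriction of $I$ to any open set.

**Representations** [DEP, Ab, AD]. There is a multiplicity-free decomposition $S=\bigoplus V_\lambda$, indexed by partitions with at most $n$ parts. The highest weight vector of $V_\lambda$ is $\delta^\lambda=\prod_j\delta_j^{\lambda_j-\lambda_{j+1}}$, where $\delta_j$ is the leading $j$-minor. Write $|\lambda|_{>i}=\sum_{j>i}\lambda_j$. Then
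$$\prod_jI_j^{\lambda_j-\lambda_{j+1}}=\bigoplus\{V_{\lambda'}:\ |\lambda'|_{>i}\ge|\lambda|_{>i}\text{ for all }i\ge0\}.\tag{2}$$
Put
$$H_{L,T}=\bigoplus\{V_\lambda:\ |\lambda|=T,\ \lambda_1\le L\}.$$
By (2), this space is spanned by the products of at most $L$ minors of total degree $T$. Also by (2), for the ideal of Theorem A, the degree $kt$ part of $I^k$ is $H_{kl,kt}$.

If $V_{\lambda'}$ occurs in $H_{L,T}V_\lambda$, the difference of the two highest weights is a weight of $H_{L,T}$. Hence
$$0\le\lambda'_j-\lambda_j\le L\quad\text{for all }j.\tag{3}$$

**Capelli operators** [HU, Kn]. Put $Z=D^G$ and $\mu_j=\lambda_j-\theta(j-1)$. Taking the eigenvalue on $V_\lambda$ identifies $Z$ with the ring of symmetric polynomials in $\mu_1,\dots,\mu_n$.

Write cotangent vectors as matrices $\xi$ whose transposes lie in $X$. The ring of principal symbols $\mathbb C[x,\xi]^G$ consists of the symmetric polynomials in the eigenvalues $y_1,\dots,y_n$ of $x\xi$. In the skew case each $y_j$ is a double eigenvalue, and we omit the extra zero in odd size.

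**Geometry** [Va, GS, Do]. Near a matrix of rank $i$, the Schur complement identifies $I_j$, up to a smooth factor, with $I_{j-i}$ on the space with parameters $(n-i,\theta,\beta)$. Blowing up the rank loci in increasing order gives a smooth variety $\widetilde X$ with a simple normal crossing divisor $E_0+\dots+E_{n-1}$, and
$$I_j\mathcal O_{\widetilde X}=\mathcal O\Bigl(-\sum_{i<j}(j-i)E_i\Bigr),\qquad K_{\widetilde X/X}=\sum_i(\nu_i-1)E_i.\tag{4}$$

Finally, put $g=2+\beta+2\theta(n-1)$. This is an integer, and
$$\nu_0-\nu_i=i\bigl(g-1-\theta(i-1)\bigr).\tag{5}$$

## 3. The relations and their spectrum

Write a linear form on $X$ as $\ell(x)=\operatorname{tr}(xu)$, where the transpose of $u$ lies in $X$. In the skew case use half the trace. Let $R_\ell$ be the vector field $x\mapsto xux$, and put
$$F_\ell(\sigma)=R_\ell-\sigma\ell\in D[\sigma].$$
We write $\mathbf e_j$ for the standard basis vectors.

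**Lemma 1.** *The operator $F_\ell(\sigma)$ maps $V_\lambda$ into $\bigoplus_jV_{\lambda+\mathbf e_j}$. Its $j$-th component is $\mu_j-\sigma$ times the $j$-th component of multiplication by $\ell$. Moreover, $F_\ell(\sigma)^*=-F_\ell(-\sigma-g)$.*

*Proof.* Let $\Omega\in Z$ have eigenvalue $\sum_j\binom{\mu_j}{2}$. The Casimir operator of the first factor of $G$ is a nonzero multiple of $\Omega$ plus an affine function of $\mathcal E$. Its symbol is proportional to $\operatorname{tr}((x\xi)^2)$.

Thus $[\Omega,\ell]$ has order one, with symbol proportional to that of $R_\ell$. Both operators kill $1$. For $\ell=\delta_1$, both send $\delta_1$ to $\delta_1^2$. Hence $R_\ell=[\Omega,\ell]$, which gives the first two claims.

The divergence of $R_\ell$ is the trace of $h\mapsto hux+xuh$ on $X$. In all three cases this trace is $g\ell$. ∎

For $L,T\ge1$, a *relation of type $(L,T)$* is an operator
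$$R=hF_{\ell_1}\cdots F_{\ell_k},\qquad h\in H_{L,T-k},\quad 0\le k\le T.$$
Let $\mathcal J_{L,T}\subset D[\sigma]$ be the left ideal that these operators generate. It is $G$-stable. For rectangular matrices and $L=1$, these are the relations of [CZ]. By Lemma 1,
$$R|_{\sigma=L'}\,H_{L',T'}\subset H_{L+L',\,T+T'}.\tag{6}$$

**Lemma 2.** *Let $f_k\in H_{L_k,T_k}$ be a finite list, and define $\pi$ by $z_k\mapsto f_k$. Put $\vartheta'=\sum L_kz_k\partial_{z_k}$. If $R=\sum_jR_j\sigma^j$ is a relation of type $(L,T)$, then*
$$\sum_jR_j\,\pi\,\vartheta'^j=\sum_\alpha h_\alpha\,\pi\,\partial_z^\alpha,\qquad h_\alpha\in H_{L+\sum\alpha_kL_k,\ T+\sum\alpha_kT_k}.$$

*Proof.* The chain rule gives a finite expansion with $h_\alpha\in S$. Apply both sides to $z^\alpha$. By (6), the left side lands in the stated space. The right side is $\alpha!\,h_\alpha$ plus terms that lie in this space by induction on $|\alpha|$. ∎

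For $c\in Z[\sigma]$, let $\hat c(\mu,\sigma)$ be the eigenvalue polynomial of the transpose $c^*$. It is a function on $(\mathbb C^n/S_n)\times\mathbb C$.

Let $0\le i\le n$, and let $\alpha\in\mathbb N^n$ satisfy $\alpha_1\ge\dots\ge\alpha_i$ and $\alpha_{i+1}\ge\dots\ge\alpha_n$. The *line $(i,\alpha)$*, with *label* $i$, is the curve parametrized by $\sigma$ through
$$\mu_j=\begin{cases}\alpha_j+1-g-\sigma+\theta(i-j),&j\le i,\\ \alpha_j-\theta(j-1),&j>i.\end{cases}$$
Distinct pairs give distinct points of $\mathbb C^n/S_n$ whenever $2\sigma\notin\mathbb Z$. Since $\mathcal E^*=-\mathcal E-\nu_0$, equation (5) gives
$$\hat{\mathcal E}=i\sigma-\nu_i-|\alpha|\quad\text{on the line }(i,\alpha).\tag{7}$$
Let $\mathcal L_{L,T}$ be the finite set of lines with $Li+|\alpha|<T$.

**Proposition 3.** *An element $c\in Z[\sigma]$ lies in $\mathcal J_{L,T}$ if and only if $\hat c$ vanishes on every line of $\mathcal L_{L,T}$. The quotient $Z[\sigma]/(Z[\sigma]\cap\mathcal J_{L,T})$ is free over $\mathbb C[\sigma]$, of rank $|\mathcal L_{L,T}|$.*

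*Proof.* **Step 1: vanishing.** Let $c\in Z[\sigma]\cap\mathcal J_{L,T}$. Then $c^*$ is a sum of operators $F^*_{\ell_k}\cdots F^*_{\ell_1}hP$, with $h\in H_{L,T-k}$. Its image has no component of degree less than $T$. This settles the lines with label $0$.

Now let $i\ge1$. Take a large integer $M$, and put
$$\lambda=\alpha+M(\mathbf e_1+\dots+\mathbf e_i),\qquad -\sigma-g=M-1-\theta(i-1).$$
This is a point of the line $(i,\alpha)$. By Lemma 1, no $F_\ell^*$ can raise the $i$-th part of a partition from $M-1$ to $M$.

Suppose that $F^*_{\ell_k}\cdots F^*_{\ell_1}hV_{\lambda'}$ has a nonzero component in $V_\lambda$. Then (3) forces $\lambda'_i\ge M-L$. Therefore
$$iM+|\alpha|=|\lambda'|+T\ge i(M-L)+T.$$
This is impossible when $Li+|\alpha|<T$. So $\hat c$ vanishes at infinitely many points of the line, and hence on the whole line.

**Step 2: symbols.** The principal symbols of the $F_\ell$ span the entries of $x\xi x$. Let $\mathfrak j\subset\mathbb C[x,\xi]$ be the ideal generated by the symbols of the relations. Consider a polynomial
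$$\phi(y)=\sum_{j=0}^La_j(y,qy^2)\,(qy)^j,\qquad a_j\in\mathbb C[y,y'].\tag{8}$$
We claim that the coefficient of $q^T$ in $\phi(y_1)\cdots\phi(y_n)$ lies in $\mathfrak j$.

This is a closed condition on polynomials $a_j$ of bounded degree, so we may assume that their constant terms are general. Hensel's lemma then gives
$$\phi=a_0(y,qy^2)\prod_{k=1}^L\bigl(1+qy\,v_k(y,qy^2)\bigr),\qquad v_k\in\mathbb C[[y,y']],$$
with $a_0(0,0)\ne0$.

Let $\mathcal B$ be the ring of power series, over $S$, in the entries of $\xi$ and of $qx\xi x$. The matrices $Y=x\xi$ and $qY^2$ have entries in $\mathcal B$. Taking logarithms and traces shows that $\prod_ja_0(y_j,qy_j^2)\in\mathcal B$.

By the Cauchy–Binet formula or its Pfaffian analogue, $\prod_j(1+y_j)$ is a combination of minors of $x$, with coefficients polynomial in $\xi$. Substitute $(qx,\ \xi v_k(Y,qY^2))$ for $(x,\xi)$. The new second matrix has the same symmetry type as $\xi$. We find that $\prod_j(1+qy_jv_k(y_j,qy_j^2))$ is a $\mathcal B$-combination of minors of $qx$. Hence
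$$\phi(y_1)\cdots\phi(y_n)\in\sum_d q^dH_{L,d}\,\mathcal B.$$
The claim follows, because $\mathfrak j$ is homogeneous in $\xi$.

**Step 3: counting.** For $d\in\mathbb N$ put
$$\operatorname{wt}(d)=\max\{j+k:\ 0\le j\le L,\ k\ge0,\ j+2k\le d\}.$$
This function takes each value below $L$ once and each value from $L$ on twice. Its multiset of values is thus $\mathbb N\sqcup(L+\mathbb N)$. So exactly $|\mathcal L_{L,T}|$ partitions $\gamma$ with at most $n$ parts satisfy $\sum_j\operatorname{wt}(\gamma_j)<T$.

Let $\gamma$ be any other partition. Choose integers $0\le w_j\le\operatorname{wt}(\gamma_j)$ with sum $T$. For all scalars $\tau_j$, the polynomial $\sum_j\tau_jq^{w_j}y^{\gamma_j}$ has the form (8). Apply Step 2 and take the coefficient of $\tau_1\cdots\tau_nq^T$. This shows that the monomial symmetric function $m_\gamma(y)$ lies in $\mathfrak j$.

Lift this expression to $\mathcal J_{L,T}$ and average over $G$. We obtain an element of $Z[\sigma]\cap\mathcal J_{L,T}$ with principal symbol $m_\gamma$. By induction on order, the quotient in the proposition is generated over $\mathbb C[\sigma]$ by $|\mathcal L_{L,T}|$ elements.

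By Step 1, restriction to the lines maps this quotient to $\mathbb C[\sigma]^{\mathcal L_{L,T}}$. The image has full rank, since the lines are distinct. So the quotient is free and the map is injective. ∎

## 4. The upper bound in Theorem A

Fix $\rho$. Put $\epsilon=s+\rho$ and $\mathcal O=\mathbb C\{\epsilon\}$. For $k\ge0$, define a space $\mathcal P_k$ of functions of the label $i$:

- In case 1, it consists of the polynomials of degree at most $k$.
- In case 2, it consists of the functions given on even and on odd $i$ by two polynomials of degree at most $k$ with the same coefficient of $i^k$.
- In case 3, it consists of all functions.

**Lemma 4.** *Let $\sigma=ls+k_0$ with $k_0\in\mathbb Z$, and fix a finite set of lines. For each $C\in\mathcal P_k$ there is $c\in Z\otimes\mathcal O$ such that $\hat c=C(i)\epsilon^k$ on each of these lines, where $i$ is its label.*

*Proof.* The image of $Z\otimes\mathcal O$ in $\mathcal O^{\rm lines}$ has finite codimension. By Taylor approximation, it contains the restriction of every function holomorphic near the finitely many points of the lines over $\epsilon=0$.

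By (7), $\hat{\mathcal E}$ minus a locally constant function restricts to $il\epsilon$. Taking products settles case 1.

In case 2, the function $\sum_j\exp(2\pi\sqrt{-1}\mu_j)$ restricts to
$$\mathbf 1_{n\text{ odd}}+\mathbf 1_{i\text{ odd}}\bigl(e^{-2\pi\sqrt{-1}\sigma}-1\bigr).$$
The last factor is $\epsilon$ times a unit. So the image also contains $\mathbf 1_{i\text{ odd}}\,\epsilon$. The products of at most $k$ factors $i$ and $\mathbf 1_{i\text{ odd}}$ span $\mathcal P_k$.

In case 3, let $d=2$ if $\theta=1/2$, and $d=1$ otherwise. Then $\sum_j\exp(2\pi\sqrt{-1}\,d\mu_j)$ restricts to $n+i(e^{-2\pi\sqrt{-1}d\sigma}-1)$. The last factor is now a unit. So the image contains $i$, and hence every function of $i$. ∎

**Lemma 5.** *In case 2, consecutive elements of $J$ have opposite parity.*

*Proof.* Let $i<i'$ be consecutive in $J$. Every $u_j$ is an integer, and $u_j$ is concave in $j$. So every $j$ strictly between $i$ and $i'$ has $u_j\ge0$, and hence $u_j\ge N_j$. Now
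$$u_j-N_j=-\tfrac12j^2+\bigl(n+\tfrac12-l\rho+l\bigr)j+\text{const}.$$
This concave function is negative at $i$ and $i'$, and it is symmetric about a point of $\frac12+\mathbb Z$. If there are integers strictly between $i$ and $i'$, they are all the integers at which it is nonnegative. Their number is therefore even. ∎

As generators $f$ of $I$, take all ordered products of $a$ minors of size $r$ and $a'$ minors of size $r+1$. Put $\sigma=ls$, and apply Lemma 2 with $(L,T)=(L_k,T_k)=(l,t)$. Then $h_\alpha$ is a form of degree $|\alpha|+1$ in $f$. So every relation produces an operator of the shape on the right of (1). Also $\mathcal E\pi=t\pi\vartheta$. Hence $b_I$ divides every polynomial in $s$ that lies in
$$\mathcal J_{l,t}+D[s]\,(ts-\mathcal E).$$

Let $\mathcal A$ be the quotient in Proposition 3, for $(L,T)=(l,t)$, tensored with $\mathcal O$. It embeds in $\mathcal O^{\mathcal L_{l,t}}$, and it is the product of its local rings at the points over $\epsilon=0$. It suffices to show that $\epsilon^m\in(ts-\mathcal E)\mathcal A$, where $m=0$ if $J$ is empty.

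On the line $(i,\alpha)$ we have
$$ts-\hat{\mathcal E}=N_is+\nu_i+|\alpha|,\qquad |\alpha|<N_i.$$
So at each point there are two possibilities. Either $ts-\mathcal E$ is a unit, or every line through the point has its label in $J$ and satisfies $ts-\hat{\mathcal E}=N_i\epsilon$. This settles the case $J=\emptyset$.

Otherwise choose $C\in\mathcal P_{m-1}$ with $C(i)=1/N_i$ on $J$. This is possible by interpolation. In case 2 we use Lemma 5: the set $J$ has at most $m$ elements of one parity and at most $m-1$ of the other. With $c$ from Lemma 4, we have $c\,(ts-\mathcal E)=\epsilon^m$ in every local ring in which $ts-\mathcal E$ is not a unit. This proves the upper bound.

## 5. The lower bound in Theorem A

Assume $J\ne\emptyset$. After passing to the slice at a matrix of rank $\min J$, we may assume $0\in J$. Choose $p\in J$ as follows.

- If $m=1$, take $p=0$.
- If $m>1$ in case 1, take $p=\max J$.
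- If $m>1$ in case 2, take the largest odd element of $J$.

Put $K=\{0\le i\le p:u_i\in\mathbb Z\}$.

### 5.1. Two-parameter families

Let $e_j$ be the sum of the squared absolute values of the $j$-minors. Then $|f|^2=e_r^ae_{r+1}^{a'}$. A *family* is an expression
$$\psi=h(x)\,h'(\bar x)\,|f|^{2(s-v)}\,(e_{r+1}/e_r)^\kappa,$$
where $h,h'$ are homogeneous polynomials and $v\in\mathbb N$.

Put $\Lambda_i=\kappa+N_i\epsilon$. By (4), the pullback of $\psi\,|dx|^2$ to $\widetilde X$ is locally a smooth density, entire in $(s,\kappa)$, times
$$\prod_{i\le r}\zeta_i^{d_i}\,\bar\zeta_i^{\,d_i'}\,|\zeta_i|^{2(\Lambda_i-u_i-1)}.\tag{9}$$
Here $\zeta_i$ is a local equation of $E_i$, and
$$d_i=\operatorname{ord}_{E_i}h-vN_i,\qquad d_i'=\operatorname{ord}_{E_i}h'-vN_i.$$

So $\psi$ continues to a meromorphic family of homogeneous, tempered distributions. Near $\epsilon=\kappa=0$ its only poles are simple poles along the lines $\Lambda_i=0$. Such a pole can occur only if
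$$u_i\in\mathbb Z\quad\text{and}\quad u_i\ge\max(d_i,d_i').\tag{10}$$
In particular, it requires $N_i>0$. We write $\operatorname{Res}_i\psi=(\Lambda_i\psi)|_{\Lambda_i=0}$, a meromorphic function of $\epsilon$.

Pointwise differential identities between families hold for the distributions when the exponents are large. They then hold everywhere by continuation. For $P\in D[\sigma]$, let $\bar P$ be the same operator written in the variables $\bar x$.

**Lemma 6.** *Given $C\in\mathcal P_k$ and finitely many families $\psi$, there is $c\in Z\otimes\mathcal O$ such that*
$$\bar c\operatorname{Res}_i\psi=C(i)\,\epsilon^k\operatorname{Res}_i\psi$$
*for all $i$ and all these $\psi$.*

*Proof.* Choose an integer $k_0$ with $k_0+lv\ge\deg h'$ for each family, and put $\sigma=ls+k_0$. Apply Lemma 2, in the variables $\bar x$, to the list consisting of $h'$, the $r$-minors and the $(r+1)$-minors. Take the numbers $L_k$ to be $k_0+lv$, $1$ and $1$ respectively. The function $\psi/h$ is the pullback of
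$$\bar z_0\,|z'|^{2(a(s-v)-\kappa)}\,|z''|^{2(a'(s-v)+\kappa)},$$
on which $\bar\vartheta'$ acts by $\sigma$.

Elements of $H_{L,T}$ vanish to order at least $T-Li$ along $E_i$. For $i\le r$, the ideals $I_r$ and $I_{r+1}$ have exactly the orders $r-i$ and $r+1-i$. So if $R$ is a relation of type $(Ml,Mt)$, then $\bar R\psi$ is a sum of terms of the form (9) with
$$d_i'\ge MN_i-\text{const},$$
where the constant is independent of $M$. For large $M$, condition (10) now shows that $\bar{\mathcal J}_{Ml,Mt}$ kills every $\operatorname{Res}_i\psi$.

Fix a small $\epsilon\ne0$. The lines are then at distinct points. By Proposition 3, $Z$ acts on the module generated by $\operatorname{Res}_i\psi$ through the algebra of functions on the finite set $\mathcal L_{Ml,Mt}$.

On $\psi$, the operator $\bar{\mathcal E}$ acts by $ts+\kappa+\text{const}$. On $\Lambda_i=0$ this equals $il\epsilon+\text{const}$. By (7), only lines with label $i$ can therefore contribute to $\operatorname{Res}_i\psi$. Now take $c$ from Lemma 4. ∎

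### 5.2. A Gaussian integral

If $p>0$, then (5) gives
$$\frac{u_p-u_0}{p}=-l\rho+g-1-\theta(p-1).$$
This is an integer. For integral $\theta$ that is clear. For $\theta=1/2$, the number $p$ is odd in case 2. It is even in case 1, because $pl\rho\in\mathbb Z$.

For a large integer $v$, put $\lambda_1=\dots=\lambda_p=vl-(u_p-u_0)/p$. Choose $\lambda_{p+1}\ge\dots\ge\lambda_n$ as nearly equal as possible, with sum $vN_p+u_p$. Since $0<N_p<l(n-p)$, this is a partition.

Put $o_i=|\lambda|_{>i}-vN_i$. For $i\le p$, the numbers $o_i$ interpolate linearly between $u_0$ and $u_p$, so
$$o_i=u_i-\theta i(p-i)\ge0.$$
For $p<i\le r$ they tend to infinity with $v$.

By (2), we can write $\prod_je_j^{\lambda_j-\lambda_{j+1}}=\sum_k|h_k|^2$, where the $h_k$ are products of minors lying in $I^v$. Define
$$\Phi(\epsilon,\kappa)=\int_X\sum_k|h_k|^2\,|f|^{2(s-v)}\,(e_{r+1}/e_r)^\kappa\, e^{-e_1}\,|dx|^2.$$
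By (10), its poles near the origin lie on the lines $\Lambda_i=0$ with $i\in K$. Put $W_i(\epsilon)=\operatorname{Res}_i\Phi$.

**Lemma 7.** *Up to a unit of $\mathcal O$, we have $W_p=\prod_{j=0}^{p-1}\Gamma(l\epsilon-\theta j)$.*

*Proof.* Let $y_1>\dots>y_n>0$ be the squared singular values. Then $e_j$ is their $j$-th elementary symmetric function. Lebesgue measure pushes forward to a positive multiple of
$$\prod_jy_j^\beta\prod_{j<k}(y_j-y_k)^{2\theta}\,dy;$$
see [FK].

Use the coordinates $\tau_0=y_1$ and $\tau_i=y_{i+1}/y_i$. The integrand becomes $\prod_i\tau_i^{\gamma_i-1}$ times a function that is smooth on $[0,\infty)\times[0,1]^{n-1}$ and decays exponentially in $\tau_0$. The exponents are
$$\gamma_i=\Lambda_i+o_i-u_i\quad(i\le r),\qquad\gamma_i=\nu_i+|\lambda|_{>i}\quad(i>r).$$
In particular, $\gamma_p=\Lambda_p$.

Restrict to $\Lambda_p=0$. For large $v$, every $\gamma_i$ with $i>p$ has positive real part on the disc $|\epsilon|\le\theta n+1$. For $i<p$ we have $\gamma_i=(p-i)(l\epsilon-\theta i)$, which has positive real part near $\epsilon=\theta n$. Near that point, the residue is therefore obtained by setting $\tau_p=0$ in the smooth factor.

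At $\tau_p=0$ the integral splits. Indeed, for $j\ge p$ the leading term of $e_j$ is $y_1\cdots y_p\,e_{j-p}(y_{p+1},\dots,y_n)$, and no power of $e_j$ with $0<j<p$ occurs.

The factor in $\tau_{p+1},\dots,\tau_{n-1}$ is holomorphic on the disc and positive at $\epsilon=0$. The other factor is
$$\int_{y_1>\dots>y_p>0}\ \prod_{j\le p}y_j^{\,l\epsilon-\theta(p-1)-1}e^{-y_j}\prod_{j<k\le p}(y_j-y_k)^{2\theta}\,dy,$$
where the common exponent of the $y_j$ is determined by $\gamma_0=pl\epsilon$. By the Laguerre form of Selberg's integral, this is a positive multiple of $\prod_{j=0}^{p-1}\Gamma(l\epsilon-\theta j)$. ∎

**Lemma 8.** *Let $C\in\mathcal P_k$.*

*(a) We have $\epsilon^k\sum_{i\in K}C(i)W_i\in\mathcal O$.*

*(b) If $C$ vanishes on $K\setminus J$, then $b_I(s)\,\epsilon^{k-1}\sum_{i\in K}C(i)W_i/N_i\in\mathcal O$.*

*Proof.* Expand each $h_j$ as an $S$-combination of monomials $f^\alpha$ with $|\alpha|=v$. This writes $\Phi$ as a finite sum $\sum\langle\psi,\varphi\rangle$. Here each $\varphi$ is a polynomial times $e^{-e_1}$, and
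$$\psi=f^\alpha\,\bar h_j\,|f|^{2(s-v)}(e_{r+1}/e_r)^\kappa.$$
These families have $d_i'\ge o_i$, so their poles have $i\in K$.

Apply (1) to $z^\alpha|z|^{2(s-v)}$ and multiply by $\bar h_j$. At $\kappa=0$ we obtain
$$b_I(s)\,\psi=\sum P'\psi',\qquad P'\in D[s],\tag{11}$$
where each $\psi'$ has the form
$$f^{\alpha'}\,\bar f^{\alpha''}\,\bar h_j\,|f|^{2(s-v')}(e_{r+1}/e_r)^\kappa,\qquad |\alpha'|=v'+1,\quad|\alpha''|=v'-v.$$
These families have $d_i\ge N_i$ and $d_i'\ge o_i$. By (10), their poles have $i\in K\setminus J$.

Take $c$ from Lemma 6 for all the $\psi$ and $\psi'$, and put $\Phi_c=\sum\langle\bar c\psi,\varphi\rangle$. The function $\Phi_c\prod_{i\in K}\Lambda_i$ is holomorphic. Weierstrass division by $\prod_{i\in K}\Lambda_i$ in the variable $\kappa$, followed by partial fractions, gives
$$\Phi_c=\text{holomorphic}+\sum_{i\in K}\frac{C(i)\,\epsilon^kW_i(\epsilon)}{\kappa+N_i\epsilon}.\tag{12}$$
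The sum of the numerators is the coefficient of $\kappa^{|K|-1}$ in the remainder. So it is holomorphic, which proves (a).

In (b), all residues of $\bar c\psi'$ vanish, so $\bar c\psi'$ is holomorphic at the origin. The operator $\bar c$ commutes with $D[s]$. Hence (11) shows that $b_I(s)\Phi_c(\epsilon,0)$ is holomorphic. Now put $\kappa=0$ in (12). ∎

### 5.3. Conclusion

If $p=0$, then $W_0$ is a unit. Lemma 8(b) with $C=1$ and $k=0$ gives $b_I(-\rho)=0$, as required.

Now let $p>0$. By Lemma 7, $W_p$ has a pole of order $d$, where $d=|K|-1$ in case 1 and $d=|K|/2$ in case 2.

In both cases $\mathcal P_d$ restricts onto $\mathbb C^K$, and $\mathcal P_{d-1}$ restricts onto a hyperplane. By Lemma 8(a), each $\epsilon^dW_i$ is holomorphic. The nonzero vector $w=(\epsilon^dW_i)|_{\epsilon=0}$ annihilates $\mathcal P_{d-1}$, by the same lemma. So the kernel of $w$ is exactly this hyperplane.

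By Lemma 8(b), the multiplicity of $-\rho$ is thus at least $d+1-k$, provided some $C\in\mathcal P_k$ satisfies
$$C|_{K\setminus J}=0,\qquad (C(i)/N_i)_{i\in K}\notin\mathcal P_{d-1}|_K.\tag{13}$$

Let $K'\subset K$ be a subset that meets $J$. On $K'$, define
$$C(i)=\prod_{j\in K'\setminus J}(N_i-N_j).$$
Interpolate $C(i)/N_i$ on $K'$ by a polynomial in $N_i$ of degree less than $|K'|$. With $J'=J\cap K'$, its coefficient in degree $|K'|-1$ is
$$\sum_{i\in J'}\frac1{N_i\prod_{j\in J'\setminus\{i\}}(N_i-N_j)}=\frac{(-1)^{|J'|-1}}{\prod_{i\in J'}N_i}.\tag{14}$$

In case 1, take $K'=K$ and $k=|K\setminus J|$. The number (14) is nonzero, so (13) holds. Here $d+1-k=|J|$.

In case 2, use this formula for $C$ separately on the even and the odd elements of $K$. By Lemma 5, the set $J\cap K$ has $2\lfloor|J|/2\rfloor$ elements, alternating in parity and starting at $0$. So $C\in\mathcal P_k$ with $k=|K\setminus J|/2$. The $N_i$ are positive and strictly decreasing. Hence their product over the even elements of $J\cap K$ exceeds their product over the odd ones. The two coefficients (14) therefore differ, so (13) holds. Here $d+1-k=\lfloor|J|/2\rfloor+1$.

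This proves Theorem A. ∎

## 6. Proof of Theorem B

Now let $I$ be generated by the $V_\lambda$ with $\lambda$ in a finite set $\Pi$. On the cone
$$\mathcal V=\{w\in\mathbb R^n:\ 0=w_0\le w_1\le\dots\le w_n\}$$
put
$$N(w)=\min_{\lambda\in\Pi}\langle\lambda,w\rangle,\qquad A(w)=\sum_j(\nu_{j-1}-\nu_j)\,w_j.$$
The coefficients of $A$ are positive and strictly decreasing.

Let $\Sigma$ be the fan consisting of the cones
$$\tau=\{w\in\mathcal V:\ \langle\lambda,w\rangle=N(w)\text{ for }\lambda\in\Pi_0,\ \ w_j=w_{j+1}\text{ for }j\in\Theta\},\tag{15}$$
where $\emptyset\ne\Pi_0\subset\Pi$ and $\Theta\subset\{0,\dots,n-1\}$. Call a cone *critical* if $A=\rho N$ on it.

### Step 1. Poles come from critical cones

At any given point of $\widetilde X$, a general translate of $\delta_j$ generates $I_j\mathcal O_{\widetilde X}$. Hence $V_\lambda$ generates $\mathcal O(-\sum|\lambda|_{>i}E_i)$, and $I\mathcal O_{\widetilde X}$ is locally a monomial ideal. An arc with contact order $w_{i+1}-w_i$ along each $E_i$ has order $N(w)$ along $I$.

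The change of variables formula [DL] gives
$$Z_I^{\rm mot}(T)=\sum_{w\in\mathcal V\cap\mathbb Z^n}\mathfrak m(w)\,\mathbb L^{-A(w)}T^{N(w)}.$$
The coefficient $\mathfrak m(w)$ depends only on the face of $\mathcal V$ whose relative interior contains $w$. Likewise, $Z^{\rm top}_I$ is a linear combination of the integrals of $e^{-A-sN}$ over the faces of $\mathcal V$. Both statements also hold for the local zeta functions.

For any triangulation of $\Sigma$, the pole order at $-\rho$ is therefore at most the largest number of critical rays in one simplicial cone.

Order the rays of $\Sigma$ with the noncritical rays first, and take the pulling triangulation. Each of its cones is spanned by the first rays of a chain $\tau_1\subset\dots\subset\tau_k$ of cones of $\Sigma$. If the first ray of $\tau_j$ is critical, then all its rays are, so $\tau_j$ is critical. Thus the pole order is at most the largest dimension of a critical cone of $\Sigma$.

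Fix a nonzero critical cone $\tau$, written as in (15). It remains to show that $-\rho$ is a root of $b_I$ of multiplicity at least $\dim\tau$.

### Step 2. The shape of a critical cone

Call a real vector $\lambda$ *admissible* if $\lambda_1\ge\dots\ge\lambda_n\ge0$ and $\langle\lambda,\cdot\rangle\ge N$ on $\mathcal V$. Let $\mathcal F$ be the rational polyhedron of admissible $\lambda$ with $\langle\lambda,\cdot\rangle=N$ on $\tau$. It contains $\Pi_0$.

Choose a rational point $\lambda^0$ in the relative interior of $\mathcal F$. A *block* is a maximal interval of indices on which $\lambda^0$ is constant. Let $\bar w$ be obtained from $w$ by averaging over each block. Put
$$\tau'=\{w\in\mathcal V:\langle\lambda^0,w\rangle=N(w)\}\supset\tau.$$

**Claim.** *If $w\in\tau'$, then $\bar w\in\tau$. Every $w\in\tau$ is constant on blocks. Finally, $\lambda^0_n>0$.*

Let $w\in\tau'$. The linear function $\langle\cdot,w\rangle$ attains its minimum on $\mathcal F$ at $\lambda^0$. So it is constant on $\mathcal F$, and it equals $N(w)$ on $\Pi_0$.

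Suppose that $j\in\Theta$ is $0$ or ends a block. Then $\lambda^0+\eta(\mathbf e_{j+1}-\mathbf e_j)\in\mathcal F$ for small $\eta>0$, where $\mathbf e_0=0$. So $w_j=w_{j+1}$. It follows that every element of $\tau'$ that is constant on blocks lies in $\tau$.

Chebyshev's sum inequality gives the first inequality in
$$N(\bar w)\ge N(w)=\langle\lambda^0,\bar w\rangle\ge N(\bar w).$$
Hence $\bar w\in\tau'$, and so $\bar w\in\tau$.

If $w\in\tau$, criticality now gives $A(\bar w)=A(w)$. The coefficients of $A$ are strictly decreasing, so this forces $w=\bar w$.

If $\lambda_n^0=0$, the indicator vector of the last block lies in $\tau$. It has $N=0<A$, which contradicts criticality. This proves the claim.

### Step 3. Functions on a chart of the blow-up

We first show: *if $\lambda$ is rational and admissible, then $\delta^{k\lambda}\in I^k$ for some $k\ge1$.*

Choose $k_0$ such that $k_0\lambda$ is integral. The monomial description in Step 1 shows that $V_{k_0\lambda}$ is integral over $I^{k_0}$. Adjoining $V_{k_0\lambda}T^{k_0}$ to the Rees algebra $\bigoplus I^kT^k$ therefore gives a finite birational extension. Its conductor is nonzero, graded and $G$-stable, so it contains some $\delta^{\lambda'}T^j$.

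Thus $(\lambda',j)+\mathbb N(k_0\lambda,k_0)$ lies in the monoid of highest weights of the Rees algebra. This monoid is finitely generated [Gr]. So its cone contains $(\lambda,1)$, and the monoid contains a positive multiple of $(\lambda,1)$, as required.

Now fix $k$ with $\Delta=\delta^{k\lambda^0}\in I^k$, and put $\mathcal R=S[I^k/\Delta]$. We exhibit two kinds of elements of $\mathcal R$.

*Monomials.* Let $\mathbb R^q\subset\mathbb R^n$ be the space of vectors that are constant on blocks. Choose finitely many rational vectors $\chi\in\mathbb R^q$ that generate the dual cone of $\tau$ in $\mathbb R^q$. By the claim, each $\chi$ is nonnegative on $\tau'$. Testing on the rays of $\Sigma$ shows that $\lambda^0+\eta\chi$ is admissible for small $\eta>0$. After rescaling $\chi$, we therefore have $\delta^\chi\in\mathcal R$.

*Unipotent coordinates.* Gaussian elimination writes every $x$ with $\Delta(x)\ne0$ uniquely as $u\cdot x'$. Here $u$ lies in the block unitriangular subgroup $U\subset G$. The matrix $x'$ is block diagonal with invertible blocks, padded with zeros if necessary.

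The entries of $u$ lie in $\mathcal R$. This is the argument of the local structure theorem [BLV]. The map
$$x\longmapsto\bigl(\xi\mapsto(\xi\Delta)(x)/\Delta(x)\bigr)\in(\operatorname{Lie}G)^*$$
has components in $\mathcal R$, and it is $U$-equivariant. It sends every $x'$ to one semisimple element. The stabilizer of that element is the block diagonal subgroup, because the block values of $\lambda^0$ are distinct and nonzero. Its orbit map is therefore a closed embedding of $U$.

Consequently,
$$h=1+\sum(\text{entries of }u)^2+\sum_\chi\delta^\chi\ \in\ \mathcal R.$$

### Step 4. The cycle

Let $\Gamma$ be the set of matrices
$$u\cdot\operatorname{diag}\bigl(e^{-w_B}C_B\bigr)_B,\qquad u\in U(\mathbb R),\quad w\in\mathbb R^q,$$
where $B$ runs over the blocks. Each $C_B$ runs over the unitary matrices of the given symmetry type with determinant $1$, or with Pfaffian $1$ in the skew case.

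For a block of length $d$, these matrices form $SU_d/SO_d$, $SU_d$ or $SU_{2d}/Sp_d$. This is a compact orientable real form of the hypersurface $\det=1$, or $\operatorname{Pf}=1$. So $\Gamma$ is an oriented manifold without boundary, of real dimension $\dim_{\mathbb C}X$.

On $\Gamma$ we have
$$\delta^\chi=e^{-\langle\chi,w\rangle},\qquad\Delta=e^{-k\langle\lambda^0,w\rangle},\qquad dx=\text{const}\cdot e^{-A(w)}\,du\,dw\,dC,$$
with a nonzero constant. The last formula holds because the block with indices $i<j\le i'$, together with the entries to its right and below it, accounts for $\nu_i-\nu_{i'}$ coordinates.

The function $h$ is real and at least $1$ on $\Gamma$. Call a function on $\Gamma$ *tame* if it is bounded by a constant times a power of $h$. The entries of $u$ are tame. Since $-\langle\chi,w\rangle\le\log h$ for every $\chi$, we also have
$$\operatorname{dist}(w,\tau)\le\text{const}\cdot\log h.\tag{16}$$

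Let $w'\in\tau$ be the point nearest to $w$. Its entries are increasing, so each $j$-minor is a tame multiple of $e^{-w'_1-\dots-w'_j}$. Hence each element of $V_\lambda$ is a tame multiple of $e^{-\langle\lambda,w'\rangle}$. We conclude:

- every element of $S$ is tame;
- every element of $I$ is a tame multiple of $e^{-\langle\lambda^0,w\rangle}$.

The linear form $A-\rho\lambda^0$ vanishes on $\tau$, and $\lambda^0$ is positive on $\tau\setminus\{0\}$. By (16), the integral
$$\int_\Gamma(\text{tame})\cdot e^{-h}\,e^{-s\langle\lambda^0,w\rangle}\,dx\tag{17}$$
therefore converges and is holomorphic for $\operatorname{Re}s>-\rho$.

### Step 5. The multiplicity

Let $f$ be a list of generators of $I$. Write $\Delta=\tilde\Delta(x,f)$, where $\tilde\Delta\in S[z]$ is homogeneous of degree $k$ in $z$. Write $h=\tilde h(x,f)$, where $\tilde h\in S[z,\tilde\Delta^{-1}]$ has degree $0$ in $z$. The function
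$$\Psi=\tilde\Delta^{s/k}e^{-\tilde h}$$
is holomorphic near the graph of $f|_\Gamma$, and $\vartheta\Psi=s\Psi$.

Applying (1) and transposing the $P_j$ gives
$$b_I(s)\,\Psi(x,f(x))\,dx=\sum_j(P_j^*Q_j\Psi)(x,f(x))\,dx+d\omega.$$
The coefficients of $\omega$ are $S$-linear combinations of derivatives of $\Psi$, evaluated at $(x,f(x))$. To justify this, note that the identity, with $b_I(\vartheta)$ in place of $b_I(s)$, is immediate for products $\Psi_1(x)\Psi_2(z)$. It involves only finite jets, so it holds for all $\Psi$.

For $\operatorname{Re}s\gg0$, the form $\omega|_\Gamma$ decays exponentially in $(u,w)$. Stokes' theorem then gives
$$b_I(s)\int_\Gamma\Psi\,dx=\sum_j\int_\Gamma P_j^*Q_j\Psi\,dx.\tag{18}$$

Each $P_j^*Q_j\Psi$ is homogeneous of degree $s+1$ in $z$. By Step 4, it restricts to $e^{-h}e^{-(s+1)\langle\lambda^0,w\rangle}$ times a polynomial in $s$ with tame coefficients. By (17), the right side of (18) is holomorphic for $\operatorname{Re}s>-\rho-1$, and (18) holds for all $\operatorname{Re}s>-\rho$.

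Now take $s=-\rho+\epsilon$ with $0<\epsilon<1$. The integral on the left of (18) is a nonzero constant times
$$\int e^{-h}\,e^{-(A-\rho\lambda^0)(w)}\,e^{-\epsilon\langle\lambda^0,w\rangle}\,du\,dw.$$
The integrand is positive. Its first two factors are bounded below when $u$ lies in a fixed ball and $\operatorname{dist}(w,\tau)\le1$. So this integral is at least a positive constant times $\epsilon^{-\dim\tau}$.

The right side of (18) stays bounded as $\epsilon\to0$. Hence $b_I$ vanishes at $-\rho$ to order at least $\dim\tau$. Together with Step 1, this proves Theorem B. ∎
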